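\documentclass[a4paper,11pt,twoside]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\db}{\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\bx}{\mathbf{x}}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]

\title{Min-max values of the energy of two-spheres\\ in compact Lie groups and symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We determine the min-max value of the energy for every homotopy class of families of based two-spheres in a simply connected compact simple Lie group $G$, or in one of its symmetric spaces. This value is $8\pi k$, where $k$ is the least integer such that the family can be deformed into a finite-dimensional space assembled from the moduli spaces of $G$-instantons of charge at most $k$. The proof rests on a trace formula for the energy and involves no analysis of bubbling. In particular, we compute the min-max values of all rational homology classes for $SU(n)$, and we show that min-max values grow at least linearly with the degree of the class.
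\end{abstract}

\section{Introduction}

The critical points of the energy
$$E(\varphi)=\frac12\int_{S^2}|\varphi^{-1}d\varphi|^2$$
on maps from the two-sphere into a compact Lie group $G$ are well understood. Uhlenbeck \cite{U} encoded them as \emph{extended solutions}, which are special holomorphic spheres in the loop group $\Omega G$. Burstall and Guest \cite{BG} classified these by means of the Morse theory of $\Omega G$, and Correia and Pacheco \cite{CP} made the classification explicit for $G_2$. Let $G$ be simple and simply connected, with the metric for which long roots have length $\sqrt2$. Then the critical values are multiples of $8\pi$ \cite{V,BR}.

For loops, Morse theory does more than list the critical points: it tells us at which energy each homology class of $\Omega G$ appears \cite{Bo}. The corresponding problem for two-spheres is the following. Let $N$ be $G$ or a symmetric space $G/K\subset G$, and let $\Omega^2N$ be the space of based maps $S^2\to N$. Given a compact polyhedron $X$ and a continuous family $\alpha:X\to\Omega^2N$, find its \emph{width}
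$$W(\alpha)=\inf_{\alpha'\simeq\alpha}\ \sup_{\kappa\in X}E\big(\alpha'(\kappa)\big).$$
Here the Palais--Smale condition fails because of bubbling \cite{SU}. Min-max theory expresses widths as sums of energies of harmonic spheres \cite{J,CM,Su}, but it does not say which sum belongs to which class. Morse-theoretic counts of minimal spheres, such as that of Moore and Ream \cite{MR}, are confined to energies low enough to exclude bubbling.

We solve this problem at all energies and for all $G$, the exceptional groups included. From the moduli spaces of framed $G$-instantons of charge at most $k$ we build a finite-dimensional space $F_k(N)$, with a map $\sigma:F_k(N)\to\Omega^2N$ whose homotopy class is given by a topological clutching construction. Our main result, Theorem \ref{main}, is that
$$W(\alpha)=8\pi\,\min\big\{k\;\big|\;\alpha \mbox{ factors through } \sigma:F_k(N)\to\Omega^2N \mbox{ up to homotopy}\big\}.$$
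Thus the right-hand side, which involves no metric, computes every min-max value.

An arbitrary map has no extended solution. It does have a holomorphic family of Cauchy--Riemann operators, namely the spatial part of the Lax pair of Ward's $(2+1)$-dimensional chiral model \cite{W1}. We prove a trace formula which bounds the energy from below by the jumping points of this family. Conversely, each instanton gives a Ward soliton, for which the bound is an equality once the kinetic energy is included. These two facts take the place of the gradient flow.

Several ingredients are due to others. The correspondence between solitons and holomorphic bundles was found by Ward \cite{W2} and Anand \cite{An}; see also \cite{DT}. The jumping points of the spatial operator were considered by Dai, Terng and Uhlenbeck \cite{DTU}. The energy of special solitons was computed in \cite{W1,IM,DP}, and Plansangkate \cite{Pl} identified it with a second Chern number for time-dependent unitons. Trace formulae of the type used here go back to Zakharov and Faddeev \cite{ZF}. Lemma \ref{det} is a version of results of Quillen \cite{Q}, Polyakov and Wiegmann \cite{PW} and Donaldson \cite{D2}. The spaces $F_k$ are modelled on Segal's configuration spaces \cite{Se}, which were applied to instantons in \cite{AJ,Gr}.

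In the last section we give applications. The width of a family in $G$ is at least $8\pi$ times its Lusternik--Schnirelmann category. For $SU(n)$ this leads to the exact width of every rational homology class, whereas for $G_2$ the instanton moduli spaces force a larger value than cup products predict. For every $N$, a non-zero homology class of degree $p$ has width at least $2\pi p/h^\vee$, where $h^\vee$ is the dual Coxeter number of $G$. We do not prove the stronger statement that the sublevel sets of $E$ have the homotopy type of the spaces $F_k(N)$.

\section{Framed bundles and instanton moduli spaces}

Throughout, $G$ is compact, simple and simply connected, with the metric fixed above. Choose a faithful representation $G\subset SO(n)$ and define $\iota$ by $\tr(\xi\eta)=-\iota\langle\xi,\eta\rangle$ on $\g$. This is the positive integer by which $\pi_3(G)\to\pi_3(U(n))$ multiplies.

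The target $N$ is either $G$ or the Cartan image $\{g\vartheta(g)^{-1}\,|\,g\in G\}$ of $G/G^\vartheta$, for an involution $\vartheta$ of $G$. We extend $\vartheta$ holomorphically to $G^\C$. Up to scale, every irreducible simply connected compact symmetric space is of this form. We write $S^2=\R^2\cup\{\infty\}$, and $\Omega^2N$ is the space of continuous maps $\varphi:S^2\to N$ with $\varphi(\infty)=1$, with the uniform topology. We put $E(\varphi)=\infty$ if $d\varphi\notin L^2$.

\subsection{The spaces $F_k$}

Let $O\subset\C$ be a domain, and use coordinates $(\zeta,w)$ on $O\times\PP$. A \emph{framed bundle} over $O$ is a holomorphic principal $G^\C$-bundle $P$ on $O\times\PP$, with a holomorphic section over $O\times\{\infty\}$, such that the set
$$J(P)=\{\zeta\in O\,|\,\mbox{$P$ is non-trivial on $\{\zeta\}\times\PP$}\}$$
of \emph{jumping values} is discrete. Over $O\setminus J(P)$ the framing extends to a unique holomorphic section $e$. In particular, an isomorphism of framed bundles is unique if it exists.

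Near a jumping value $\zeta_0$, choose a continuous section $f$ extending the framing, and write $e=f\psi$. The restriction of $\psi$ to the product of a small circle about $\zeta_0$ with $\PP$ has a degree in $\pi_3(G^\C)=\Z$. Its absolute value $m(\zeta_0)$ is the local second Chern number, and we call it the \emph{charge} of $\zeta_0$.

Let $M_j$ be the moduli space of $G^\C$-bundles on $\PP\times\PP$ with $c_2=j$, trivialized over $\{\zeta=\infty\}\cup\{w=\infty\}$. It is a smooth fine moduli space of complex dimension $2h^\vee j$ \cite{BFG}. It is also the space of framed instantons of charge $j$ on $S^4$, and the space of based holomorphic spheres of degree $j$ in $\Omega G$ \cite{At,D1}.

Suppose that $U$ is a rectangle with closure in $O$ and that $\partial U\cap J(P)=\emptyset$. Gluing $P|_U$ to the trivial bundle by means of $e$, we obtain a point $P_U\in M_j$, where $j$ is the total charge in $U$. A family $P_\kappa$ is \emph{continuous} at $\kappa_0$ if, for each such $U$ for $P_{\kappa_0}$, the point $(P_\kappa)_U$ is defined near $\kappa_0$ and is continuous at $\kappa_0$. This is the case for a family given by $\db$-operators which depend continuously on $\kappa$ in $C^\infty_{\rm loc}$.

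Set $\Sigma=\{\zeta\,|\,|\im\zeta|<\pi/2\}$ and define
$$F_k(G)=\big\{\mbox{framed bundles $P$ over $\Sigma$}\,\big|\,J(P)\subset\{|\re\zeta|<1\},\ \mbox{total charge}\leq k\big\}.$$
A basic neighbourhood of $P$ consists of those $P'$ for which $P'_U$ lies in a given neighbourhood of $P_U$, where $U\supset J(P)$. This topology is Hausdorff and first countable, and it induces the notion of continuity just described. The stratum $F_j(G)\setminus F_{j-1}(G)$ is an open subset of $M_j$. The strata are glued by letting jumping values disappear at the two edges of $\Sigma$.

A framed bundle over a strip $\{|\im\zeta|<\delta\}$ is \emph{symmetric} if it has a holomorphic involution $I$ which covers $(\zeta,w)\mapsto(-\zeta,w)$, preserves the framing and satisfies $I(pg)=I(p)\vartheta(g)$. For $N\neq G$, we let $F_k(N)\subset F_k(G)$ be the subspace of symmetric bundles.

\subsection{Clutching and compression}

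An \emph{admissible family of charge at most $k$} is a continuous family $(P_\kappa)_{\kappa\in X}$ of framed bundles over a strip $\{|\im\zeta|<\delta\}$, with total charge at most $k$ and with all jumping values in some set $\{|\re\zeta|<R\}$. If $N\ne G$, we also require the bundles to be symmetric. Continuous maps $X\to F_k(N)$ are examples.

Such a family gives a topological bundle over $X\times[-R,R]\times\PP$. Choose a section $f$ which extends the framing and equals $e$ at $\zeta=R$; it is unique up to homotopy. Define $g$ by
\begin{equation}\label{clutch}
e=fg\ \mbox{ at $\zeta=-R$}\quad(N=G),\qquad\quad I(f)=fg\ \mbox{ at $\zeta=0$}\quad(N\neq G).
\end{equation}
In the first case $g$ takes values in $G^\C$. In the second it takes values in the identity component of $\{g\in G^\C\,|\,\vartheta(g)=g^{-1}\}$. In both cases this space deformation retracts onto $N$. So, identifying $\PP$ with $S^2$ by $w=y+ix$, we obtain the \emph{clutching class} of the family in $[X,\Omega^2N]$.

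\begin{lem}\label{compress}
Given an admissible family of charge at most $k$ and $0<\eta<1$, there is a continuous map $\beta:X\to F_k(N)$ with the same clutching class, all of whose jumping values satisfy $|\re\zeta|<\eta$.
\end{lem}
\begin{proof}
Rescaling $\zeta$ does not change the clutching class, so we may assume that $R=\eta$. For each $\kappa$ there is $c\in(0,\delta)$ such that the lines $\im\zeta=\pm c$ miss $J(P_\kappa)$, and this condition is open in $\kappa$. Hence there are numbers $c_1,\ldots,c_l$ and a partition of unity $\rho_1,\ldots,\rho_l$ on $X$ such that the lines $\im\zeta=\pm c_i$ miss $J(P_\kappa)$ for $\kappa\in\operatorname{supp}\rho_i$.

Cut $P_\kappa$ along each of these pairs of lines and translate the outer parts away from the real axis by $\frac\pi2\rho_i(\kappa)$. Fill the gaps with the trivial bundle, glued by $e$. The result is a continuous family over $\{|\im\zeta|<\delta+\pi/2\}$, with the same charges and the same symmetry. It is unchanged near the real axis. Its restriction to $\Sigma$ is the required $\beta$.
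\end{proof}

\section{Determinants of Cauchy--Riemann operators}

Let $z=z_1+iz_2$ be a coordinate on $\C$ and let $A\in L^2(\C,\mathfrak{gl}_n(\C))$, with $\|A\|^2=\int\tr AA^*$. Write $T=\db^{-1}:\dot H^{-1/2}\to\dot H^{1/2}$, and consider $K_A=TA$ as an operator on $\dot H^{1/2}(\C,\C^n)$.

Cwikel's inequality \cite{Cw} says that $u(z)|\nabla|^{-1/2}$ lies in the weak Schatten class $S_{4,\infty}$, with norm at most $C\|u\|_{L^4}$. Applying it twice gives $\|K_A\|_{S_3}\leq C\|A\|$. So the regularized determinant \cite{Si}
$$d(A)={\det}_3(1+K_A)$$
is an entire function of $A$, and $d(A)\neq0$ exactly when $\db+A:\dot H^{1/2}\to\dot H^{-1/2}$ is invertible. Define
$$Q(A,A')=\frac1\pi\int\tr(A\,\partial TA'),\qquad S(A)=\frac1\pi\|A\|^2+\re Q(A,A)-\log|d(A)|^2.$$
The function $e^{-S}$ is continuous on $L^2$, and it is invariant under linear changes of $z$ when $A$ is regarded as a $(0,1)$-form. If $\chi=TA$, then
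\begin{equation}\label{quad}
\frac1\pi\|A\|^2+\re Q(A,A)=\frac2\pi\Big\|\db\,\frac{\chi+\chi^*}{2}\Big\|^2.
\end{equation}
Moreover,
\begin{equation}\label{small}
|\log d(A)|\leq C\|A\|^3,\qquad |S(A)|\leq C\|A\|^2\qquad\mbox{for small $\|A\|$}.
\end{equation}

A continuous map $g:S^2\to GL_n(\C)$ with $dg\in L^2$ is a multiplier of $\dot H^{\pm1/2}$. It acts by $g\cdot A=gAg^{-1}-(\db g)g^{-1}$, and $d(g\cdot0)\neq0$. Conversely, suppose that $A$ is smooth with compact support and $d(A)\neq0$. The bundle of degree zero on $\PP$ defined by $\db+A$ then has no non-zero section vanishing at $\infty$. Hence it is trivial, and $A=g\cdot 0$ for a smooth $g$.

\begin{lem}\label{det}
The following hold:
\begin{itemize}
\item[(a)] $S(g\cdot A)=S(A)$ if $g$ is unitary;
\item[(b)] $S(A)\geq0$ for all $A$;
\item[(c)] for a loop $g_t$ of based maps $S^2\to GL_n(\C)$, continuous in $C^0\cap W^{1,2}$, the winding number of $d(g_t\cdot0)$ is, up to sign, the degree of $g$ in $\pi_3(GL_n(\C))$.
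\end{itemize}
\end{lem}
\begin{proof}
Suppose that $d(A)\ne0$, and let $\delta A=[\xi,A]-\db\xi$ with $\xi$ smooth on $\PP$. Put $K=K_A$ and $L=K_{\db\xi}$. The identity $\xi T-T\xi=T(\db\xi)T$ gives $\delta K=[\xi,K]-L(1+K)$. Therefore
$$\delta\log d=\tr\big((1+K)^{-1}K^2\,\delta K\big)=-\tr(K^2L).$$
The kernel of $T$ is $1/\pi(z-z')$. If $A$ is smooth with compact support, the same identity yields
$$-\tr(K^2L)=\frac1{\pi^2}\iint\frac{\tr\big(A(z)A(z')(\xi(z')-\xi(z))\big)}{(z-z')^2}=Q(A,[\xi,A]).$$
By continuity, the two outer terms agree for every $A\in L^2$. Since $Q$ is symmetric, we obtain
\begin{equation}\label{anomaly}
\delta\Big(\log d-\frac12Q(A,A)\Big)=Q(A,\db\xi)=\frac1\pi\int\tr(A\,\partial\xi).
\end{equation}
If $A$ is a smooth form on $\PP$, integration by parts now gives
$$\delta S=\frac2\pi\re\int\tr(\xi F_A),\qquad F_A=\partial A+\db A^*+[A,A^*].$$

The curvature $F_A$ is Hermitian, so $\delta S=0$ for skew-Hermitian $\xi$. As $\pi_2(U(n))=0$, this proves (a) for smooth data. The general case follows by approximation.

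If $\xi$ is Hermitian and $A_t=e^{t\xi}\cdot0$, differentiating once more gives
$$\frac{d^2}{dt^2}S(A_t)=\frac4\pi\big\|\db\xi+[A_t,\xi]\big\|^2\geq0.$$
Both $S(A_t)$ and its derivative vanish at $t=0$, so $S(e^\xi\cdot0)\geq0$. By (a) and polar decomposition, $S\geq0$ on smooth compactly supported potentials. These are dense, and (b) follows.

For (c) we may take $g$ smooth. Put $\theta=dg\,g^{-1}$, so that $A=-\theta_{\bar z}$ and $\xi=\theta_t$. By the Maurer--Cartan equation and integration by parts, the right-hand side of (\ref{anomaly}) equals
$$-\frac1{2\pi}\frac{d}{dt}\int\tr(\theta_z\theta_{\bar z})+\frac{i}{4\pi}\int\tr\big(\theta_t[\theta_1,\theta_2]\big).$$
Thus the winding number of $d$ is $\frac1{24\pi^2}\int\tr\theta^3$.
\end{proof}

\section{A trace formula for the energy}

Let $\varphi\in\Omega^2G$ have finite energy and let $v\in L^2(\R^2,\g)$. The \emph{pencil} of $(\varphi,v)$ is the family of operators
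\begin{gather*}
D_\mu=V_\mu+a(\mu),\qquad V_\mu=(\mu^2-1)\partial_y-2\mu\,\partial_x,\\
a(\mu)=a_0+\mu a_1,\qquad a_0=\varphi_y\varphi^{-1},\qquad a_1=\varphi_x\varphi^{-1}+v.
\end{gather*}
In Ward's model, $v$ is the initial velocity. If $\tilde D_\mu$ denotes the pencil of $(\varphi^{-1},\varphi^{-1}v\varphi)$, a direct computation shows that
\begin{equation}\label{reflect}
\tilde D_\mu=-\mu^2\,\varphi^{-1}\circ D_{-1/\mu}\circ\varphi.
\end{equation}

Let $\mu$ lie in the upper half-plane $\HH$ and put $s=\im\mu$. There is a linear coordinate $z$ on $\R^2$ with $V_\mu=\partial_{\bar z}$, and its area element is
\begin{equation}\label{area}
dz_1\,dz_2=\frac{dx\,dy}{8s(1+|\mu|^2)}.
\end{equation}
Using this coordinate and $A=a(\mu)$, we define $S(\mu)$ and $d(\mu)$. Since $d(\mu)=\det_3(1+V_\mu^{-1}a(\mu))$, the function $d$ is holomorphic on $\HH$. By (\ref{small}) and (\ref{area}),
\begin{equation}\label{dinfty}
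\log d(it)=O(t^{-3/2})\qquad\mbox{as $t\to\infty$}.
\end{equation}
In particular, the zeros of $d$ are isolated. From now on $\|\cdot\|$ is the $L^2$ norm of matrix functions with respect to $dx\,dy$. Set
$$u(\mu)=S(\mu)+\frac{\|a_0\|^2}{4\pi}\,\frac{s}{1+|\mu|^2}.$$
By Lemma \ref{det}, $u\geq0$, and the corresponding function for the pencil (\ref{reflect}) is $u(-1/\mu)$.

\begin{lem}\label{poisson}
There is a positive measure $\nu$ on $\R$, of mass $(\|a_0\|^2+\|a_1\|^2)/4\pi$, such that
$$u(\mu)=\int_\R\frac{s}{|\mu-r|^2}\,d\nu(r)-\log|d(\mu)|^2.$$
\end{lem}
\begin{proof}
We use the unitary Fourier transform, with dual variables $(k_1,k_2)$. For $k_2\neq0$, the symbol of $V_\mu$ is $ik_2(\mu-r_1)(\mu-r_2)$, where $r_1,r_2$ are real and $r_1r_2=-1$. Write
$$\frac{\hat a(\mu)}{k_2(\mu-r_1)(\mu-r_2)}=\frac{c_1}{\mu-r_1}+\frac{c_2}{\mu-r_2},\qquad\Delta_j=|\mu-r_j|^2.$$
Since $a_0$ and $a_1$ are skew-Hermitian, the adjoint of $\chi=V_\mu^{-1}a(\mu)$ is $-V_{\bar\mu}^{-1}a(\bar\mu)$. Hence the Fourier transform of $(\chi+\chi^*)/2$ is $-s(c_1/\Delta_1+c_2/\Delta_2)$. From (\ref{quad}) and (\ref{area}) we get
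$$S(\mu)+\log|d(\mu)|^2=\frac{s}{4\pi}\int\frac{k_2^2\,|\Delta_2c_1+\Delta_1c_2|^2}{(1+|\mu|^2)\Delta_1\Delta_2}\,dk.$$
By the identity $r_1\Delta_2-r_2\Delta_1=(r_1-r_2)(1+|\mu|^2)$, the integrand equals
$$\sum_{j=1,2}\frac{|\hat a_0+r_j\hat a_1|^2}{(1+r_j^2)\Delta_j}-\frac{|\hat a_0|^2}{1+|\mu|^2}.$$
The last term cancels the correction in the definition of $u$, and the sum defines $\nu$. The two vectors $(1,r_j)/\sqrt{1+r_j^2}$ are orthonormal, which gives the mass of $\nu$.
\end{proof}

We identify $\Sigma$ with $\HH$ by $\mu=ie^\zeta$, and introduce the weight
$$\varpi(\mu)=\tfrac12\im\mu\,\big(1+|\mu|^{-2}\big)=\cos(\im\zeta)\cosh(\re\zeta).$$

\begin{thm}\label{trace}
Let $\mu_j$ be the zeros of $d$ in $\HH$, and $n_j$ their orders. Then
\begin{equation}\label{traceineq}
E(\varphi)+\frac12\int_{\R^2}|v|^2\ \geq\ 8\pi\sum_j\frac{n_j}{\iota}\,\varpi(\mu_j).
\end{equation}
Equality holds if, for each $r\in\R$, there is $\psi_r\in\Omega^2G$ with $D_r\psi_r=0$, and $\sup_rE(\psi_r)<\infty$.
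\end{thm}
\begin{proof}
By Lemma \ref{poisson} and (\ref{dinfty}), $t\,u(it)\to(\|a_0\|^2+\|a_1\|^2)/4\pi$ as $t\to\infty$. Applying this also to the pencil (\ref{reflect}) and adding, we find
\begin{equation}\label{ends}
\lim_{t\to\infty}t\,\big(u(it)+u(i/t)\big)=\frac\iota\pi\Big(E(\varphi)+\frac12\int|v|^2\Big).
\end{equation}
Consider the Green functions
$$\Gamma_j(\mu)=\log\frac{|\mu-\bar\mu_j|^2}{|\mu-\mu_j|^2},\qquad \lim_{t\to\infty}t\,\big(\Gamma_j(it)+\Gamma_j(i/t)\big)=8\varpi(\mu_j).$$
For any finite set of zeros, $u-\sum n_j\Gamma_j$ is superharmonic by Lemma \ref{poisson}. Its lower limit on $\R\cup\{\infty\}$ is non-negative, because $u\geq0$. So it is non-negative on $\HH$, and (\ref{ends}) gives (\ref{traceineq}).

Now suppose that the maps $\psi_r$ exist, and let $\mu=r+is$ with $|\mu|\leq1$. The gauge transformation $\psi_r^{-1}$ takes $a(\mu)$ to $\psi_r^{-1}(D_\mu-D_r)\psi_r$, whose $L^2$ norm is $O(s)$, uniformly in $r$. By Lemma \ref{det}(a), (\ref{small}) and (\ref{area}), $u(\mu)=O(s)$ as $s\to0$. The pencil (\ref{reflect}) satisfies the same hypothesis, with the maps $\varphi^{-1}\psi_{-1/r}$, where $\psi_\infty=1$. Hence $u$ tends to zero at every point of $\R\cup\{\infty\}$. It follows that $d$ has finitely many zeros and that $u=\sum n_j\Gamma_j$. So equality holds.
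\end{proof}

\begin{rem}
Suppose that $\varphi$ is harmonic and $v=0$. With $\lambda=(\mu-i)/(\mu+i)$, and up to the usual choice of conventions, a based extended solution of $\varphi$ solves $D_\mu\psi=0$ for all $\mu\neq\pm i$. Hence equality holds in (\ref{traceineq}), and the only possible zero is $\mu=i$, where $\varpi=1$. In view of Lemma \ref{det}(c), we recover the quantization of energy of \cite{V,BR}.
\end{rem}

\subsection{The framed bundle of a map}

For $\bx=(x,y)\in\R^2$, consider the holomorphic section
$$s_\bx(\zeta)=(\zeta,\,y+ix\cosh\zeta)$$
of $\Sigma\times\PP\to\Sigma$, and put $s_\infty(\zeta)=(\zeta,\infty)$. Since $\re\cosh\zeta>0$, these sections identify $\Sigma\times S^2$ with $\Sigma\times\PP$. On the finite part, the vector fields of type $(0,1)$ are spanned by $\partial_{\bar\mu}$, taken at fixed $\bx$, and $V_\mu$.

Thus a smooth pencil defines a holomorphic bundle over $\Sigma\times\C$. It has a distinguished smooth section $f$, and $fg$ is holomorphic when $\partial_{\bar\mu}g=0$ and $D_\mu g=0$. We say that a framed bundle $P$ is \emph{presented} by the pencil if it has this form over $\Sigma\times\C$, and $f$ extends continuously to the framing. Then $e=f\psi$, where
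$$D_\mu\psi_\mu=0,\qquad\psi_\mu(\infty)=1.$$
In the two situations below, $\psi_\mu$ is continuous in $C^0\cap W^{1,2}$ for $\mu\notin J(P)$. Hence $d\neq0$ off $J(P)$. Lemma \ref{det}(c), applied on a small circle, shows that
\begin{equation}\label{order}
\operatorname{ord}_{\mu_j}d=\iota\,m(\mu_j)\qquad\mbox{for $\mu_j\in J(P)$}.
\end{equation}
The variation of the coordinate $z$ with $\mu$ does not affect the degree, since $z$ can be chosen continuously over the enclosed disc.

\begin{prop}\label{direct}
Let $(\varphi_\kappa)_{\kappa\in X}$ be a $C^\infty$-continuous family of maps into $N$, equal to $1$ outside a fixed disc, with $\max E(\varphi_\kappa)<8\pi(k+1)$. Then its homotopy class is the clutching class of an admissible family of charge at most $k$.
\end{prop}
\begin{proof}
Take the pencils with $v=0$. Their coefficients have compact support, so $f$ is holomorphic near $w=\infty$ and the bundles extend over $\Sigma\times\PP$. By Grothendieck's theorem, a $G^\C$-bundle on $\PP$ is trivial when its associated vector bundle is. So the jumping values are zeros of $d$, and we have a continuous family of framed bundles $P_\kappa$.

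Choose $\delta>0$ with $8\pi(k+1)\cos\delta>\max E(\varphi_\kappa)$. By Theorem \ref{trace} and (\ref{order}), the total charge of $P_\kappa$ in $\{|\im\zeta|<\delta\}$ is at most $k$, and the jumping values in this strip satisfy $\cosh(\re\zeta)<k+1$.

If $N\neq G$, then $\vartheta(\varphi)=\varphi^{-1}$. The map $\zeta\mapsto-\zeta$ corresponds to $\mu\mapsto-1/\mu$ and preserves each section $s_\bx$. So (\ref{reflect}) shows that
\begin{equation}\label{inv}
I\big(f(\zeta,\bx)\big)=f(-\zeta,\bx)\,\varphi(\bx)
\end{equation}
defines a symmetry of $P_\kappa$. Thus the family is admissible over $\{|\im\zeta|<\delta\}$.

Take $R$ large and $\mu=ie^R$. By (\ref{area}), the operators $V_\mu+t\,a(\mu)$, $0\leq t\leq1$, are invertible for all $\kappa$. Their based solutions give a homotopy from the family $\psi_{ie^R}$ to the constant $1$. By (\ref{reflect}), the same argument gives a homotopy from $\psi_{ie^{-R}}$ to $\varphi$. Comparing with (\ref{clutch}) and (\ref{inv}), we see that the clutching class is that of $\varphi$.
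\end{proof}

\section{Solitons associated to instantons}

Let $P\in F_k(G)$ and $\bx\in S^2$. The bundle $s_\bx^*P$ over $\HH$ has the section $e$ off the finite set $J=J(P)$, and we use $e$ to extend it across $\R\cup\{\infty\}$. Choose a holomorphic section over the closed half-plane and express $e$ in terms of it. This gives a loop in $G^\C$. Apply to it the Iwasawa decomposition \cite{PS}, which says that multiplication $\Lambda^+G^\C\times\Omega G\to\Lambda G^\C$ is a diffeomorphism. We obtain a unique holomorphic section $f(\cdot,\bx)$ such that
$$e=f\psi,\qquad\psi_\mu(\bx)\in G\ \mbox{ for $\mu\in\R$},\qquad\psi_\infty(\bx)=1.$$
By the reflection $\psi_{\bar\mu}=\overline{\psi_\mu}$, the map $\psi$ is holomorphic in $\mu$ on the Riemann sphere minus $J\cup\bar J$. We define
$$\sigma(P)=\psi_0\in\Omega^2G.$$

Both $f$ and $\psi$ are smooth in $\bx\in\R^2$, and they depend continuously on $(P,\bx)$ as long as $P$ stays in one stratum of $F_k(G)$. Also,
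\begin{equation}\label{decay}
\psi_\mu-1=O(|\bx|^{-1}),\qquad\nabla\psi_\mu=O(|\bx|^{-2}),
\end{equation}
uniformly for $\mu$ in compact subsets of the complement of $J\cup\bar J$ in the Riemann sphere. Indeed, take a holomorphic section of $P$ near $J\times\{\infty\}$ which extends the framing. On small annuli about $J$ it differs from $e$ by a holomorphic function $\gamma(\zeta,1/w)$ with $\gamma(\zeta,0)=1$. For large $\bx$, the bundle $s_\bx^*P$ is the trivial bundle reglued by $\gamma\big(\zeta,(y+ix\cosh\zeta)^{-1}\big)$. This gluing function satisfies the estimates (\ref{decay}), and $\psi$ depends smoothly on it.

\begin{prop}\label{soliton}
The bundle $P$ is presented by the pencil of $(\sigma(P),v)$ for some $v\in L^2$, and
$$E(\sigma(P))+\frac12\int|v|^2=8\pi\sum_{\mu_j\in J}m(\mu_j)\,\varpi(\mu_j).$$
Moreover, $\psi$ has at $\mu_j$ a pole of order at most $\iota\,m(\mu_j)$.
\end{prop}
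\begin{proof}
The section $f$ is holomorphic along each $s_\bx$. So, with respect to $f$, the holomorphic structure of $P$ is given by $\partial_{\bar\mu}$ and $V_\mu+a(\mu)$, where $a$ is smooth on $\HH\times\R^2$ and holomorphic in $\mu$. Since $e$ is holomorphic, $a=-(V_\mu\psi)\psi^{-1}$.

This formula extends $a$ to an entire function of $\mu$, which is $\g$-valued on $\R$. It is $O(|\mu|)$ at infinity, because $\psi_\infty=1$. Hence $a=a_0+\mu a_1$, and setting $\mu=0$ gives $a_0=\varphi_y\varphi^{-1}$ with $\varphi=\sigma(P)$. By (\ref{decay}), $a_0$ and $a_1$ are $O(|\bx|^{-2})$, and the maps $\psi_r$, $r\in\R$, have bounded energy. The energy formula now follows from Theorem \ref{trace} and (\ref{order}).

By (\ref{decay}), the columns of $\psi_\mu-1$ lie in $\dot H^{1/2}$, while those of $a(\mu)$ lie in $L^{4/3}\subset\dot H^{-1/2}$. Therefore
$$\psi_\mu-1=-\big(1+V_\mu^{-1}a(\mu)\big)^{-1}V_\mu^{-1}a(\mu).$$
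By Cramer's rule for analytic Fredholm families, the order of the pole of the inverse operator is at most the order of the zero of $d$.
\end{proof}

\begin{prop}\label{cont}
The map $\sigma:F_k(G)\to\Omega^2G$ is continuous, and it sends $F_k(N)$ into $\Omega^2N$. For each continuous $\beta:X\to F_k(N)$, the clutching class of $\beta$ is the homotopy class of $\sigma\circ\beta$.
\end{prop}
\begin{proof}
Let $P_l\to P$ in $F_k(G)$ and $\bx_l\to\bx$ in $S^2$. Choose a rectangle $U\subset\Sigma$ containing $J(P)$ and $[-1,1]$. The bundles $P_l'=(P_l)_U$ converge to $P$ within its stratum. Let $\psi^l$ and $\psi'^l$ be the functions of $\mu$ associated to $P_l$ and $P_l'$ at the point $\bx_l$, and set $\chi_l=\psi^l(\psi'^l)^{-1}$.

The two bundles agree over $U$, so $\chi_l$ is holomorphic there. Its only singularities in $\HH$ are poles at $J(P_l)\setminus U$, of total order at most $\iota k$ by Proposition \ref{soliton}. These points leave every compact subset of $\Sigma$ and satisfy $|\re\zeta|<1$. After passing to a subsequence, they converge to a finite set $Y\subset\R\setminus\{0\}$.

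Let $b_l$ be the Blaschke product which vanishes at these poles, to the same orders. Since $\chi_l$ is orthogonal on $\R$, the maximum principle bounds its operator norm on $\HH$ by $|b_l|^{-1}$. Now $|b_l|\to1$ locally uniformly off $Y$, and $\chi_l(\bar\mu)=\overline{\chi_l(\mu)}$. So the $\chi_l$ form a normal family on the Riemann sphere minus $Y$. Every limit is bounded, hence constant, hence equal to $\chi_l(\infty)=1$.

It follows that $\psi$ is continuous in $(P,\bx,\mu)$ for $\mu$ on the closed imaginary half-axis with $|\re\zeta|\geq1$, the end points $\mu=0,\infty$ included. In particular, $\sigma$ is continuous. Likewise $f_l=f_l'\chi_l^{-1}$ converges over $[-1,1]$, so $f$ is a continuous section for the whole family.

Suppose that $P$ is symmetric. Then $I(e)=e$, and $I$ preserves each section $s_\bx$. By the uniqueness of the Iwasawa decomposition, $\vartheta(\psi_{-1/\mu})=c\,\psi_\mu$, with $c$ independent of $\mu$. Putting $\mu=\infty$ and $\mu=0$, we get $c=\vartheta(\varphi)=\varphi^{-1}$, where $\varphi=\sigma(P)$. Since $\varphi(\infty)=1$, the map $\varphi$ takes values in $N$. Furthermore, (\ref{inv}) holds.

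Finally, moving $\mu$ along the imaginary axis deforms the value of $\psi$ at $\zeta=1$ to $\psi_\infty=1$, and its value at $\zeta=-1$ to $\psi_0=\varphi$. As in Proposition \ref{direct}, this identifies the clutching class.
\end{proof}

\section{Min-max values of the energy}

The next lemma shows, in particular, that widths do not change if only smooth families are allowed.

\begin{lem}\label{smooth}
Let $\alpha:X\to\Omega^2N$ be continuous, with $\sup E(\alpha(\kappa))<c$. Then $\alpha$ is homotopic to a $C^\infty$-continuous family of maps, equal to $1$ outside a fixed disc, with maximal energy less than $c$.
\end{lem}
\begin{proof}
Regard $N$ as a submanifold of the space of matrices. Each $\alpha(\kappa)$ can be approximated, uniformly and in energy, by smooth matrix functions equal to $1$ near $\infty$. Take a fine finite cover of $X$, one such approximation $\varphi_i$ for each of its members, and a subordinate partition of unity $\rho_i$. Then $\sum\rho_i(\kappa)\varphi_i$ is uniformly close to $\alpha(\kappa)$. By convexity, its energy is at most $\max_iE(\varphi_i)$. Compose it with the nearest point projection onto $N$, whose derivative has norm close to $1$ near $N$.
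\end{proof}

\begin{thm}\label{main}
Let $X$ be a compact polyhedron, $\alpha:X\to\Omega^2N$ a continuous map and $k\geq0$ an integer. The following are equivalent:
\begin{itemize}
\item[(i)] $W(\alpha)<8\pi(k+1)$;
\item[(ii)] $\alpha$ is homotopic to $\sigma\circ\beta$ for some continuous $\beta:X\to F_k(N)$;
\item[(iii)] $W(\alpha)\leq8\pi k$.
\end{itemize}
Consequently, $W(\alpha)=8\pi k$ for the least $k$ which satisfies (ii).
\end{thm}
\begin{proof}
Assume (i). By Lemma \ref{smooth} and Proposition \ref{direct}, $\alpha$ represents the clutching class of an admissible family of charge at most $k$. By Lemma \ref{compress}, this is the clutching class of a map $\beta:X\to F_k(N)$. Proposition \ref{cont} then gives (ii).

Assume (ii) and fix $0<\eta<1$. By Lemma \ref{compress} and Proposition \ref{cont}, we may suppose that all jumping values of $\beta$ satisfy $|\re\zeta|<\eta$. There $\varpi\leq\cosh\eta$, so Proposition \ref{soliton} gives
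$$E\big(\sigma(\beta(\kappa))\big)\leq8\pi k\cosh\eta\qquad\mbox{for all $\kappa\in X$}.$$
Letting $\eta\to0$, we obtain (iii). Clearly (iii) implies (i).

Finally, $W(\alpha)$ is finite, since $\alpha$ is homotopic to a smooth family. The last assertion follows.
\end{proof}

For a homology class $c\in H_p(\Omega^2N)$, with any coefficients, let $W(c)$ be the infimum of the numbers $t$ such that $c$ is represented by a cycle in $\{E<t\}$. A singular cycle is carried by a compact polyhedron. Hence Theorem \ref{main} gives
\begin{equation}\label{homology}
W(c)=8\pi\min\big\{k\,\big|\,c\in\sigma_*H_p(F_k(N))\big\}.
\end{equation}

\section{Widths of homology classes}

\subsection{Category and growth}

\begin{thm}\label{cat}
Let $\alpha:X\to\Omega^2G$ have width $8\pi k$. Then $X$ is covered by $k+1$ open sets on each of which $\alpha$ is null-homotopic. In particular, $\alpha^*$ annihilates every product of $k+1$ cohomology classes of positive degree.
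\end{thm}
\begin{proof}
Write $\alpha\simeq\sigma\circ\beta$ with $\beta:X\to F_k(G)$, and choose $k+1$ distinct horizontal lines in $\Sigma$. Let $X_i$ be the open set on which the $i$th line contains no jumping value. There are at most $k$ jumping values, so the sets $X_i$ cover $X$. The clutching class can be computed along any horizontal line. Over $X_i$ we may take $f=e$ along the $i$th line, so the class is trivial there.
\end{proof}

\begin{thm}\label{growth}
Every non-zero class $c\in H_p(\Omega^2N)$, with coefficients in a field, satisfies $W(c)\geq2\pi p/h^\vee$.
\end{thm}
\begin{proof}
Let $W(c)=8\pi k$. By (\ref{homology}), $c$ comes from a cycle in $F_k(N)$. The image $C$ of this cycle is compact and metrizable. It is a countable union of compact subsets of the manifolds $M_0,\ldots,M_k$, so its covering dimension is at most $4h^\vee k$. Choose a cohomology class of $\Omega^2N$ which pairs non-trivially with $c$. Since $\Omega^2N$ is an ANR, this class pulls back to a non-zero \v{C}ech class of degree $p$ on $C$. Hence $p\leq4h^\vee k$.
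\end{proof}

\begin{rem}
For the round sphere $S^n$, $n\geq3$, the linear rate is exact. By May's model for $\Omega^2S^n$ \cite{May}, each homology class of degree $p$ is carried by juxtapositions of at most $p/(n-2)$ members of a fixed smooth family $S^{n-2}\to\Omega^2S^n$. So its width is also bounded above by a constant multiple of $p$.
\end{rem}

\subsection{The groups $SU(n)$}

With the Pontryagin product,
$$H_*(\Omega^2SU(n);\Q)=\Lambda(x_1,x_3,\ldots,x_{2n-3}),$$
where $x_{2j+1}$ is primitive of degree $2j+1$.

\begin{thm}
Let $c\in H_p(\Omega^2SU(n);\Q)$ be non-zero. Then $W(c)=8\pi\ell$, where $\ell$ is the largest number of factors in a monomial of $c$.
\end{thm}
\begin{proof}
A product of $\ell$ of the dual cohomology generators pairs non-trivially with $c$. So $W(c)\geq8\pi\ell$, by Theorem \ref{cat}.

Pontryagin products are represented by juxtaposing maps supported in disjoint discs. By Lemma \ref{smooth} and the conformal invariance of $E$, widths are therefore subadditive under products. It remains to show that $W(x_{2j+1})\leq8\pi$ for $0\leq j\leq n-2$.

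The tangent bundle of $\C P^{n-1}$ has a nowhere vanishing section $t_b\in\operatorname{Hom}(b,b^\perp)$ over $\C P^j$, because its real rank exceeds $2j$. For $b\in\C P^j$ and $z\in\PP$, let $L_b(z)$ be the graph of $t_b/z$. Given a line $L$ and $\lambda\in S^1$, put $\gamma_\lambda(L)=\lambda\pi_L+\pi_L^\perp$. The maps
$$\varphi_{\lambda,b}(z)=\gamma_\lambda\big(L_b(z)\big)\,\gamma_\lambda(b)^{-1}$$
lie in $\Omega^2SU(n)$ and have energy $2\pi|\lambda-1|^2\leq8\pi$. They are constant for $\lambda=1$. So the family factors through a suspension, and $[S^1\times\C P^j]$ is sent to a primitive class.

Let $\tau$, $a$ and $h$ be the generators of the cohomology of $S^1$, $S^2$ and $\C P^j$, respectively. Under the evaluation map $S^1\times S^2\times\C P^j\to SU(n)$, the primitive generator of degree $2j+3$ pulls back to a non-zero multiple of
$$\tau\big((a+h)^{j+1}-h^{j+1}\big)=(j+1)\,\tau a h^j\neq0.$$
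Hence our family carries a non-zero multiple of $x_{2j+1}$.
\end{proof}

\subsection{The group $G_2$}

In this case $H_*(\Omega^2G_2;\Q)=\Lambda(x_1,x_9)$. Cup products give only the lower bound $8\pi$ for the widths of both generators, but the two classes behave differently.

\begin{prop}
We have $W(x_1)=8\pi$ and $W(x_9)\geq16\pi$.
\end{prop}
\begin{proof}
The class $x_1$ comes from the subgroup $SU(2)$ of a long root, which is isometrically embedded and generates $\pi_3(G_2)$. So $W(x_1)=8\pi$.

It is standard that $M_1$ is the product of $\C^2$, acting by translations, with the minimal nilpotent orbit $\mathcal O$. The open subset of $F_1(G)$ on which no jumping value is real is contractible: translate the jumping value towards the nearer edge of $\Sigma$. By excision, $\tilde H_p(F_1(G))\cong H_{p-1}(\mathcal O)$.

For $G_2$, the orbit $\mathcal O$ retracts onto $G_2/SU(2)$, which has the rational homology of $S^{11}$. Thus $H_9(F_1(G_2);\Q)=0$, and (\ref{homology}) gives $W(x_9)\geq16\pi$.
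\end{proof}

\end{document}
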